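# Exact controllability of 1D quantum anharmonic oscillators with a uniform electric field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a quantum particle on the real line, confined by a polynomial potential and driven by a uniform electric field (the control). For every confining polynomial of degree at least four, we prove that this system is globally exactly controllable in finite time, with smooth and arbitrarily small controls. Any finite number of states may be steered simultaneously. The result holds for the states whose $k$-th eigenfunction coefficient decays like $e^{-\sigma k^\alpha}$ with $\alpha>1$, and we show that it fails for $\alpha<1$.

Earlier exact controllability results for bilinear Schrödinger equations concern compact domains and couplings that decay polynomially. Here the couplings decay exponentially. We bound them from below, and we absorb the resulting infinite loss of regularity with a Newton scheme in Gevrey classes.

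## 1 Introduction

### 1.1 Main result

Let $V$ be a real polynomial of degree $2m\geqslant4$ with positive leading coefficient. A particle trapped by $V$ and placed in a uniform electric field obeys

$$
i\frac{\partial\psi}{\partial t}=-\frac{\partial^2\psi}{\partial x^2}+V(x)\psi-u(t)\,x\,\psi,\qquad x\in\mathbb R,\ t\in(0,T).\tag{1}
$$

In this control system,

- the state is the wave function $\psi(t)\in L^2(\mathbb R,\mathbb C)$,
- the control is the amplitude $u(t)\in\mathbb R$ of the field.

The self-adjoint operator $A:=-d^2/dx^2+V$ has simple eigenvalues $\lambda_0<\lambda_1<\cdots$ and an orthonormal basis $(\varphi_k)_{k\in\mathbb N}$ of real eigenfunctions. For $\alpha>0$, we set

$$
\mathcal E_\alpha:=\big\{f\in L^2(\mathbb R);\ \exists\, C,\sigma>0,\ \forall k\in\mathbb N,\ |\langle f,\varphi_k\rangle|\leqslant Ce^{-\sigma k^\alpha}\big\}.\tag{2}
$$

**Theorem 1.** *Let $\alpha>1$, $N\geqslant1$ and $\epsilon>0$. Let $(\psi_0^p)_{1\leqslant p\leqslant N}$ and $(\psi_f^p)_{1\leqslant p\leqslant N}$ be two orthonormal families of elements of $\mathcal E_\alpha$. There exists $T_0>0$ such that, for every $T\geqslant T_0$, there is a control $u\in C_c^\infty((0,T),\mathbb R)$, with $\|u\|_{L^\infty}<\epsilon$, for which the solutions of (1) with $\psi^p(0)=\psi_0^p$ satisfy*

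$$
\psi^p(T)=\psi_f^p,\qquad p=1,\dots,N.
$$

**Remark 1.** In particular, any two eigenstates are joined exactly. Moreover, any unitary transformation of $\operatorname{Span}(\varphi_0,\dots,\varphi_{N-1})$ is realized by one smooth pulse, with no leakage to the other levels and no error on the phase.

**Remark 2.** No genericity is required of $V$: the theorem covers $x^4$, $x^2+gx^4$ with $g>0$, and the double wells. The assumption on the degree is necessary, because the harmonic oscillator is not controllable (see [22] by Mirrahimi and Rouchon).

### 1.2 An infinite loss of regularity

The linearization of (1) involves the dipolar coefficients

$$
b_{jk}:=\langle x\varphi_j,\varphi_k\rangle .
$$

On a bounded interval, their analogues generically behave like $k^{-3}$. Beauchard and Laurent [6] showed that a smoothing effect compensates exactly for this decay, so that the inverse mapping theorem applies. For (1), $b_{jk}$ decays exponentially in $k$, and dividing by it costs infinitely many derivatives.

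However, $k$ is comparable to $\lambda_k^\rho$, where

$$
\rho:=\frac{m+1}{2m},
$$

and $\rho<1$ precisely when $V$ is not quadratic. Thus the expected loss, $\exp(C\lambda_k^\rho)$, can be absorbed in a Gevrey class that contains compactly supported functions. The proof has four parts.

- We bound $|b_{jk}|$ from below when $k-j$ is odd.
- We control the high modes of the linearized system near a superposition of eigenstates. As in [6], this is a trigonometric moment problem.
- We cancel the high modes of (1) exactly, by a Newton scheme on shrinking time intervals.
- We adjust the finitely many remaining modes by resonant averaging and Brouwer's theorem.

### 1.3 Additional results

#### 1.3.1 Lower bounds for the dipolar coefficients

For $a\in\mathbb R$, we write $\lambda_k(a)$ and $b_{jk}(a)$ for the quantities associated with $A_a:=A-ax$.

**Theorem 2.** *For almost every $a\in\mathbb R$ and every $j\in\mathbb N$, there exists $C>0$ such that*

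$$
|b_{jk}(a)|\geqslant e^{-Ck(\log k)^2}\quad\text{for every large }k\text{ such that }k-j\text{ is odd}.\tag{3}
$$

*If $m\geqslant3$, this holds for every $a$, with the lower bound $e^{-Ck}$.*

The parity condition is needed, since $b_{jk}=0$ when $V$ and $k-j$ are even.

#### 1.3.2 Optimality of the exponent

**Theorem 3.** *If $\psi(0)\in\mathcal E_1$, $T>0$ and $u\in L^1((0,T),\mathbb R)$, then the solution of (1) satisfies $\psi(T)\in\mathcal E_1$.*

Consequently, Theorem 1 is false in $\mathcal E_\alpha$ for $\alpha<1$, in the Schwartz space and in every $D(A^n)$, even with large controls.

### 1.4 A brief bibliography

#### 1.4.1 Exact controllability

The obstruction of Ball, Marsden and Slemrod [3] shows that the space of states must be chosen with care. On a bounded interval, local exact controllability was proved in [4] by Beauchard, and in optimal spaces in [6]. Global results are due to Beauchard and Coron [5], who also linearize around superpositions of eigenstates, and to Nersesyan [24].

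The closest statement to Theorem 1 is [23] by Morancey and Nersesyan. It gives the simultaneous global exact controllability of $N$ equations on an interval, for a generic dipolar moment whose coefficients are bounded below by $c/k^3$. On the circle, with several controls, global exact controllability in small time was recently obtained in [25] by Nersesyan and in [11] by Buffe, Duca and Robert.

On the line, Boussaïd and Duca [10] consider the harmonic oscillator with other control potentials. They control a linearized system and leave the bilinear problem open. Bloch, Brockett and Rangan [8] obtain exact transfers in trapped ion models, where each control operator preserves finite dimensional subspaces. To our knowledge, it was not known, for any polynomial $V$, whether (1) can be steered exactly from $\varphi_0$ to $\varphi_1$.

#### 1.4.2 Approximate controllability

Approximate controllability is known in a wide setting, which includes unbounded domains. We refer to [14] by Chambrion, Mason, Sigalotti and Boscain, to [9] by Boscain, Caponigro, Chambrion and Sigalotti, and, for small times, to [7] by Beauchard and Pozzoli. Our Subsection 2.4 is a Gevrey version of the averaging method of Chambrion [13]. A topological argument was used by Caponigro and Sigalotti [12] to control finite dimensional projections exactly.

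#### 1.4.3 Other tools

Quadratic iterations on shrinking time intervals were used for bilinear parabolic equations in [1] by Alabau-Boussouira, Cannarsa and Urbani (see also [19] by Marbach). Gevrey controls appear, for boundary control of the Schrödinger equation, in [20] by Martin, Rosier and Rouchon.

Bachas [2] used recursions between the matrix elements of the powers of $x$ to prove upper bounds for the quartic oscillator. We use such recursions for both upper and lower bounds. The contour deformation of Subsection 3.3 is a rigorous form of Landau's quasi-classical method [17, §51].

### 1.5 Structure of this article

In Section 2, we deduce Theorem 1 from Theorem 2. In Section 3, we prove Theorems 2 and 3. Section 4 lists open problems. Appendix A deals with a non-resonance condition, and Appendix B with moment problems.

### 1.6 Notations

After rescaling $x$, $t$ and $u$, we assume that $V$ is monic. The norm of $L^2(\mathbb R)$ is $\|\cdot\|$, and $\mathcal S=\bigcap_nD(A^n)$ is the Schwartz space. Operators act on $N$-tuples componentwise, and the norm of an $N$-tuple is the maximum of the norms of its components. The positive constants $c,C$ may vary. For $\delta\in(0,1]$, the symbol $K(\delta)$ denotes any quantity of the form $\exp(C\delta^{-C})$.

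The Bohr–Sommerfeld rule (see [16] and [21, Section 5.1]) gives

$$
\lambda_k\sim c\,k^{1/\rho},\qquad \lambda_k-\lambda_j\geqslant c\,(k-j)\,k^{1/\rho-1}\geqslant c\,(k-j)^{1/\rho}\quad\text{for }k>j.\tag{4}
$$

Since $x^2\leqslant A+C$, we also have

$$
\|xf\|\leqslant\eta\|Af\|+C\eta^{-1}\|f\|,\qquad \eta\in(0,1],\ f\in D(A).\tag{5}
$$

## 2 Exact controllability

In this section, $\alpha>1$ and $N$ are given. We fix $s$, $\theta$ and $\theta_1$ such that

$$
\rho<\theta<\frac1s<\theta_1<1,\qquad \frac1s<\alpha\rho .
$$

We also fix a nonnegative $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$ and $|\widehat\chi(\xi)|\leqslant Ce^{-|\xi|^{\theta_1}}$, where $\widehat\chi(\xi):=\int\chi(t)e^{i\xi t}dt$. A Gevrey bump function of order less than $1/\theta_1$ has this decay.

For $r\in(0,1]$, $f\in\mathcal S$, and a smooth function $g$ of $t$ with values in $\mathbb C$ or $L^2$, we set

$$
\|f\|_r:=\sum_{n\geqslant0}\frac{r^n}{n!^s}\|A^nf\|,\qquad [g]_r(t):=\sum_{n\geqslant0}\frac{r^n}{n!^s}\|g^{(n)}(t)\|,\qquad \mathcal G_r:=\{f\in\mathcal S;\ \|f\|_r<\infty\}.
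$$

Leibniz's formula gives $[ug]_r\leqslant[u]_r[g]_r$. The function $\Lambda(y):=\sum_n y^n/n!^s$ satisfies

$$
c(1+y)^{-1}e^{sy^{1/s}}\leqslant\Lambda(y)\leqslant e^{sy^{1/s}},\qquad y\geqslant0.\tag{6}
$$

The upper bound follows from $\sum a_n^s\leqslant(\sum a_n)^s$, and the lower bound from Stirling's formula at $n=\lfloor y^{1/s}\rfloor$. In particular, $[\chi]_1$ is bounded. Moreover,

$$
\sup_k\Lambda(r|\lambda_k|)\,|\langle f,\varphi_k\rangle|\leqslant\|f\|_r\leqslant\sum_k\Lambda(r|\lambda_k|)\,|\langle f,\varphi_k\rangle|,\tag{7}
$$

so that $\mathcal E_\alpha\subset\mathcal G_1$. Finally, $\|A^nf\|^2\leqslant\|f\|\,\|A^{2n}f\|$. Hence a sequence that is bounded in $\mathcal G_r$ and tends to zero in $L^2$ also tends to zero in $\mathcal G_{r'}$ for $r'<r$.

In Subsections 2.2 to 2.4, we make two assumptions.

- **(H1)** For every $j$, we have $|b_{jk}|\geqslant\exp(-\lambda_k^\theta)$ for all large $k$ with $k-j$ odd.
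- **(H2)** For every $k$, we have $b_{k,k+1}\neq0$, and $\lambda_l-\lambda_j=\lambda_{k+1}-\lambda_k$ only if $(l,j)=(k+1,k)$.

They are removed in Subsection 2.5.

### 2.1 Well posedness of the Cauchy problem

On an interval $I=[t_0,t_1]$, consider

$$
i\psi'=A\psi-u(t)x\psi+F.\tag{8}
$$

Let $u$ be smooth and real. By [21, Theorem 1.2 and Section 5.1], the homogeneous equation has a unitary propagator, which is strongly continuous on every $D(A^n)$. Hence, for $\psi(t_0)\in\mathcal S$ and $F\in C^\infty(I,\mathcal S)$, there is a unique solution $\psi\in C^\infty(I,\mathcal S)$. Two solutions with $F=0$ and controls $u,\widetilde u$ satisfy

$$
\sup_I\|\psi-\widetilde\psi\|\leqslant\|\psi(t_0)-\widetilde\psi(t_0)\|+\|u-\widetilde u\|_{L^1}\sup_I\|x\psi\|.\tag{9}
$$

If $u$ and $F$ vanish near $t$, then $[\psi]_r(t)=\|\psi(t)\|_r$.

The next result shows that the Gevrey regularity propagates, with an arbitrarily small loss of radius.

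**Proposition 1.** *Let $0<\delta<r\leqslant1$ and $M\geqslant1$. Assume that $\sup_I[u]_r\leqslant M$ and $\int_I[u]_r\leqslant M$. Then, for $t\in I$,*

$$
[\psi]_{r-\delta}(t)\leqslant e^{CM^2/\delta}\Big([\psi]_r(t_0)+2\int_I[F]_r\Big),\tag{10}
$$

$$
[x\psi]_{r-\delta}(t)\leqslant CM\delta^{-s}[\psi]_r(t)+[F]_r(t),\tag{11}
$$

*where $C$ depends only on $V$ and $s$.*

**Proof of Proposition 1:** Put $a_n:=\|\psi^{(n)}\|$, $b_n:=\|x\psi^{(n)}\|$, $f_n:=\|F^{(n)}\|$ and $u_n:=|u^{(n)}|$. We differentiate (8) $n$ times. The symmetry of $A-ux$ and (5) give respectively

$$
a_n'\leqslant\sum_{l=1}^n\binom nl u_lb_{n-l}+f_n,\tag{12}
$$

$$
b_n\leqslant\eta\Big(a_{n+1}+\sum_{l=0}^n\binom nl u_lb_{n-l}+f_n\Big)+C\eta^{-1}a_n.\tag{13}
$$

Take $\eta:=\delta/(2M)$ and $\varrho(t):=r-2\eta\int_{t_0}^t[u]_r$, which belongs to $[r-\delta,r]$. Define

$$
w_n:=\frac{\varrho^n}{n!^s},\qquad \widetilde w_n:=(n+1)^{1-s}w_n=\frac{(n+1)w_{n+1}}{\varrho}.
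$$

We have $\binom nl w_n=\binom nl^{1-s}w_lw_{n-l}$, and $\binom nl\geqslant n-l+1$ for $1\leqslant l\leqslant n$. Therefore

$$
\binom nl w_n\leqslant w_l\widetilde w_{n-l}\quad(l\geqslant1),\qquad \binom nl\widetilde w_n\leqslant w_l\widetilde w_{n-l}\quad(l\geqslant0).
$$

For a fixed $n_0$, let

$$
X:=\sum_{n\leqslant n_0}w_na_n,\qquad Y:=\sum_{n\leqslant n_0}nw_na_n,\qquad Z:=\sum_{n<n_0}\widetilde w_nb_n .
$$

Since $\eta[u]_r\leqslant1/2$, (13) gives $Z\leqslant2\eta Y/\varrho+2\eta[F]_r+2C\eta^{-1}X$. Then (12) gives

$$
X'\leqslant\frac{\varrho'}{\varrho}Y+[u]_rZ+[F]_r\leqslant2C\eta^{-1}[u]_rX+2[F]_r .
$$

We obtain (10) by applying Gronwall's lemma and letting $n_0\to\infty$.

Next, we sum (13), with $\eta=1/(2M)$, against the weights $(r-\delta)^n/n!^s$ for $n\leqslant n_0$. After absorption and passage to the limit, we find

$$
[x\psi]_{r-\delta}\leqslant[\psi']_{r-\delta}+[F]_r+CM[\psi]_r .
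$$

This proves (11), because $(n+1)^s(r-\delta)^n\leqslant C\delta^{-s}r^{n+1}$. $\Box$

### 2.2 Controllability of the linearized system

Our reference family is the real orthonormal $N$-tuple

$$
z_*:=\Big(\frac{\varphi_{2p-2}+\varphi_{2p-1}}{\sqrt2}\Big)_{1\leqslant p\leqslant N}.
$$

Let $j(p,k)$ be the element $j$ of $\{2p-2,2p-1\}$ for which $k-j$ is odd. By (4) and (H1), we may fix $J\geqslant2N$ such that, for all $k>J$ and all $p$,

$$
\lambda_k\geqslant1,\qquad \lambda_{k+1}-\lambda_k>\lambda_{2N-1}-\lambda_0,\qquad |b_{j(p,k),k}|\geqslant e^{-\lambda_k^\theta}.
$$

Let $\mathcal H_n:=\operatorname{Span}(\varphi_0,\dots,\varphi_n)$, let $P$ be the orthogonal projection on $\mathcal H_J$, and let $Q:=\mathrm{Id}-P$.

**Proposition 2.** *There exists $\eta_1\in(0,1)$ with the following property. Let $0<\delta<r\leqslant1$, $t_0\in\mathbb R$, $t_1:=t_0+\delta$, and let $f\in\mathcal G_r^N$ satisfy $\|f-z_*\|\leqslant\eta_1$. There exists $v\in C_c^\infty((t_0,t_1),\mathbb R)$ such that the solution of*

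$$
i\Psi'=A\Psi-v(t)\,x\,e^{-itA}Pf,\qquad\Psi(t_0)=0,\tag{14}
$$

*satisfies $Q\big(f+e^{it_1A}\Psi(t_1)\big)=0$, and*

$$
\sup_t\,[v]_{r-\delta}\leqslant K(\delta)\|Qf\|_r .\tag{15}
$$

*On bounded subsets of $\mathcal G_r^N$, the map $f\mapsto v$ is continuous from $L^2$ to $L^\infty$.*

**Proof of Proposition 2:** Write $f^p_k:=\langle f^p,\varphi_k\rangle$. By Duhamel's formula, we must solve

$$
i\sum_{j\leqslant J}b_{jk}\,f_j^p\,\widehat v(\lambda_k-\lambda_j)=-f_k^p,\qquad k>J,\ 1\leqslant p\leqslant N.\tag{16}
$$

Let $\Omega:=\{\pm(\lambda_k-\lambda_j);\ j\leqslant J<k\}$ and $\omega_{p,k}:=\lambda_k-\lambda_{j(p,k)}$. By the choice of $J$, the numbers $\lambda_k-\lambda_j$ with $j<2N$ and $k>J$ are pairwise distinct. We look for $v$ such that $\widehat v(\omega_{p,k})=d_{p,k}$, and $\widehat v=0$ at the other positive points of $\Omega$.

*First step: We determine the $d_{p,k}$.* Fix $J_1>J$ such that $\lambda_{k+1}-\lambda_k>\lambda_J-\lambda_0+1$ for $k\geqslant J_1$. Then a point $\lambda_k-\lambda_j$ of $\Omega$ with $k>J_1$ comes from only one pair $(j,k)$. Thus (16) splits into independent finite systems.

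For each $k>J_1$, we get

$$
i\sum_{q=1}^N f^p_{j(q,k)}\,b_{j(q,k),k}\,d_{q,k}=-f^p_k,\qquad 1\leqslant p\leqslant N .
$$

The matrix $(f^p_{j(q,k)})_{p,q}$ depends on $k$ only through its parity, and it equals $\mathrm{Id}/\sqrt2$ when $f=z_*$.

The equations with $J<k\leqslant J_1$ form one square system for the $d_{q,k}$ with $J<k\leqslant J_1$. Its matrix depends linearly on $Pf$. When $f=z_*$, it is diagonal, with nonzero entries $ib_{j(p,k),k}/\sqrt2$.

If $\eta_1$ is small, all these systems are invertible. Their solutions depend continuously on $f$ and, by (7),

$$
|d_{p,k}|\leqslant C\,e^{\lambda_k^\theta}\,\Lambda(r\lambda_k)^{-1}\,\|Qf\|_r .
$$

*Second step: We construct $v$.* The set $\Omega$ is symmetric and uniformly separated. By (4), it has at most $CR^\rho$ points in any interval of length $R\geqslant1$. With the functions $\chi_\omega$ of Proposition 7 (in Appendix B), we define

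$$
v:=\sum_{p=1}^N\sum_{k>J}2\,\Re\big(d_{p,k}\,\chi_{\omega_{p,k}}\big).
$$

We use (6), the bound $\omega_{p,k}\leqslant\lambda_k+C$, and the inequality $s\big(r^{1/s}-(r-\delta)^{1/s}\big)\geqslant\delta$. They give

$$
[v]_{r-\delta}\leqslant K(\delta)\|Qf\|_r\sum_{k>J}\lambda_k\exp\big(\lambda_k^\theta-\delta\lambda_k^{1/s}\big)\leqslant K(\delta)\|Qf\|_r,
$$

because $\theta<1/s$. The function $v$ has the prescribed moments. The continuity of $f\mapsto v$ follows by dominated convergence. $\Box$

### 2.3 Exact cancellation of the high modes

We now show that every family close to $z_*$ can be sent exactly into $\mathcal H_J^N$.

**Proposition 3.** *Let $r\in(0,1]$. There exist $\eta_0,C>0$ and a map*

$$
\Gamma:\{f\in\mathcal G_r^N;\ \|f-z_*\|_r\leqslant\eta_0\}\to\mathcal H_J^N,
$$

*continuous for the $L^2$ topology, with the following property. For each $f$, there is a control $v\in C_c^\infty((-1,0),\mathbb R)$ that steers $e^{iA}f$ at time $-1$ to $\Gamma(f)$ at time $0$, and*

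$$
\|\Gamma(f)-f\|+\|v\|_{L^\infty}\leqslant C\|Qf\|_r .
$$

One step of the iteration is described by the next lemma.

**Lemma 1.** *There is a function $K_0(\delta)=\exp(C\delta^{-C})$ with the following property. Assume that $0<4\delta<r\leqslant1$, $\|f-z_*\|_r\leqslant\eta_1$ and $K_0(\delta)\|Qf\|_r\leqslant1$. Let $v$ be given by Proposition 2, and let $\psi$ solve (1) with control $v$ and $\psi(t_0)=e^{-it_0A}f$. Then $f^+:=e^{it_1A}\psi(t_1)$ satisfies*

$$
\sup_t\,[v]_{r-4\delta}+\|f^+-f\|_{r-4\delta}\leqslant K_0(\delta)\|Qf\|_r,\qquad\|Qf^+\|_{r-4\delta}\leqslant K_0(\delta)\|Qf\|_r^2.\tag{17}
$$

**Proof of Lemma 1:** Let $e:=\|Qf\|_r$. If $K_0$ is large enough, then $[v]_{r-\delta}\leqslant K(\delta)e\leqslant1$, and Proposition 1 applies with $M=1$. By (11) with $u=0$,

$$
[xe^{-itA}f]_{r-\delta}\leqslant K(\delta),\qquad[xe^{-itA}Qf]_{r-\delta}\leqslant K(\delta)e .
$$

The function $\xi:=\psi-e^{-itA}f$ vanishes near $t_0$ and solves (8) with $u=v$ and $F=-vxe^{-itA}f$. Hence (10) and (11) give

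$$
[\xi]_{r-2\delta}+[x\xi]_{r-3\delta}\leqslant K(\delta)e .
$$

With $\Psi$ as in (14), the function $\Delta:=\xi-\Psi$ vanishes near $t_0$ and solves

$$
i\Delta'=A\Delta-vx\big(\xi+e^{-itA}Qf\big).
$$

Thus $[\Delta]_{r-4\delta}\leqslant K(\delta)e^2$ by (10). Since $v=0$ near $t_1$, we have bounded $\|\xi(t_1)\|_{r-4\delta}$ and $\|\Delta(t_1)\|_{r-4\delta}$. Finally, $f^+-f=e^{it_1A}\xi(t_1)$ and $Qf^+=Qe^{it_1A}\Delta(t_1)$. $\Box$

**Proof of Proposition 3:** Set

$$
\delta_n:=\frac r{16(n+1)^2},\qquad t_n:=-1+\sum_{l<n}\delta_l,\qquad r_n:=r-4\sum_{l<n}\delta_l .
$$

Then $r_n>r/2$, and $t_n$ tends to some $t_\infty<0$. Starting from $f_0:=f$, we apply Lemma 1 on $[t_n,t_{n+1}]$, with radius $r_n$. This defines $v_n$ and $f_{n+1}:=f_n^+$. Let

$$
e_n:=\|Qf_n\|_{r_n},\qquad \log C_1:=\sum_{n\geqslant0}2^{-n-1}\log K_0(\delta_n)<\infty .
$$

As long as the construction is possible, (17) gives $e_n\leqslant(C_1e_0)^{2^n}$. Since $\log K_0(\delta_n)$ grows polynomially, there exists $C_2$ such that

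$$
\sum_{n\geqslant0}K_0(\delta_n)(C_1e_0)^{2^n}\leqslant C_2e_0\quad\text{when }C_1e_0\leqslant\tfrac12 .
$$

We have $e_0\leqslant\eta_0$. Choose $\eta_0$ with $C_1\eta_0\leqslant1/2$ and $(1+C_2)\eta_0\leqslant\eta_1$. By induction, the assumptions of Lemma 1 hold at every step.

The sequence $(f_n)$ converges in $\mathcal G_{r/2}^N$, uniformly with respect to $f$. Its limit $\Gamma(f)$ satisfies $Q\Gamma(f)=0$ and $\|\Gamma(f)-f\|\leqslant C_2e_0$. Also $\sum_n\sup_t[v_n]_{r/2}\leqslant C_2e_0$, so $v:=\sum_nv_n$ belongs to $C_c^\infty(-1,0)$ and $\|v\|_{L^\infty}\leqslant C_2e_0$.

The corresponding solution satisfies $\psi(t_n)=e^{-it_nA}f_n$ for every $n$, and it evolves freely after $t_\infty$. Hence $\psi(0)=\Gamma(f)$. Each map $f\mapsto f_n$ is $L^2$-continuous, by Proposition 2 and (9). So is their uniform limit $\Gamma$. $\Box$

### 2.4 Approximate rotations in Gevrey norms

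For $k\in\mathbb N$ and $\zeta\in\mathbb C$, consider the skew-adjoint operator

$$
X_k(\zeta):f\mapsto\zeta\langle f,\varphi_k\rangle\varphi_{k+1}-\overline\zeta\langle f,\varphi_{k+1}\rangle\varphi_k .
$$

Fix a *word* $(k_1,\dots,k_L)\in\mathbb N^L$. For $\zeta\in\mathbb C^L$ and $\varepsilon\in(0,1]$, we define

$$
\Pi(\zeta):=e^{X_{k_L}(\zeta_L)}\cdots e^{X_{k_1}(\zeta_1)},
$$

$$
v_{\varepsilon,\zeta}(t):=2\varepsilon\sum_{\nu=1}^L\chi(\varepsilon t-\nu+1)\,\Re\Big(\frac{\zeta_\nu\,e^{-i(\lambda_{k_\nu+1}-\lambda_{k_\nu})t}}{i\,b_{k_\nu,k_\nu+1}}\Big).\tag{18}
$$

Let $\psi$ solve (1) with this control and $\psi(0)=f$. We put $U_\varepsilon(\zeta)f:=e^{iLA/\varepsilon}\psi(L/\varepsilon)$. By (9), this is an $L^2$-continuous function of $\zeta$.

**Proposition 4.** *Let $0<r<r_0\leqslant1$ and $f\in\mathcal G_{r_0}$. Then $\|U_\varepsilon(\zeta)f-\Pi(\zeta)f\|_r\to0$ as $\varepsilon\to0$, uniformly for $\zeta$ in compact sets.*

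**Proof of Proposition 4:** It suffices to consider sequences along which $\varepsilon\to0$ and $\zeta$ converges. We have $[v_{\varepsilon,\zeta}]_1\leqslant C\varepsilon$, so Proposition 1 applies on $[0,L/\varepsilon]$ with $M$ independent of $\varepsilon$. Hence $U_\varepsilon(\zeta)f$ is bounded in $\mathcal G_{(r+r_0)/2}$, and so is $\Pi(\zeta)f$. We only need to prove convergence in $L^2$.

By Proposition 1 and the equation, $\|x\psi(t)\|$ and $\|A\psi(t)\|$ are uniformly bounded. Thus the functions

$$
y^\varepsilon(\tau):=e^{i\tau A/\varepsilon}\psi(\tau/\varepsilon),\qquad \tau\in[0,L],
$$

are uniformly Lipschitz, with values in a compact subset of $L^2$. Let $y$ be the uniform limit of a subsequence. The coefficients of $y^\varepsilon$ satisfy

$$
y_l^\varepsilon(\tau)=\langle f,\varphi_l\rangle+i\sum_jb_{jl}\int_0^\tau\varepsilon^{-1}v_{\varepsilon,\zeta}(\sigma/\varepsilon)\,e^{i(\lambda_l-\lambda_j)\sigma/\varepsilon}\,y_j^\varepsilon(\sigma)\,d\sigma .
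$$

Since $(b_{jl})_j\in\ell^2$, the series converges uniformly in $\varepsilon$. By the Riemann–Lebesgue lemma and (H2), only the pairs $\{j,l\}=\{k_\nu,k_\nu+1\}$ contribute on $[\nu-1,\nu]$ in the limit. On this interval we get

$$
y'=\chi(\tau-\nu+1)X_{k_\nu}(\zeta_\nu)\,y .
$$

Therefore $y(L)=\Pi(\zeta)f$. $\Box$

### 2.5 Proof of Theorem 1

**Proposition 5.** *Assume (H1) and (H2). Let $f\in\mathcal G_{1/2}^N$ be orthonormal and let $\epsilon>0$. For every large enough $T$, there exists $v\in C_c^\infty((0,T),\mathbb R)$, with $\|v\|_{L^\infty}<\epsilon$, that steers $f$ to $z_*$ in time $T$.*

**Proof of Proposition 5:** We take $r:=1/4$. We extend the elements of $SU(\mathcal H_n)$ by the identity on $\mathcal H_n^\perp$. The operators $e^{X_k(\zeta)}$ generate the special unitary group of $\operatorname{Span}(\varphi_k,\varphi_{k+1})$. Hence every element of $SU(\mathcal H_n)$ equals $\Pi(\zeta)$ for some word with letters less than $n$.

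*First step: We parametrize the orthonormal families of $\mathcal H_J$.* They form a compact manifold $\mathcal M\subset\mathcal H_J^N$, on which $SU(\mathcal H_J)$ acts transitively. The Lie algebra $\mathfrak{su}(\mathcal H_J)$ is simple, so it has a basis $Y_1,\dots,Y_d$ made of conjugates of operators $X_k(\zeta)$ with $k<J$. For $g\in SU(\mathcal H_J)$, the map

$$
\tau\in\mathbb R^d\mapsto e^{\tau_1Y_1}\cdots e^{\tau_dY_d}g
$$

is a local diffeomorphism at $0$. It has the form $\Pi(\zeta(\tau))$, with a fixed word and a continuous function $\zeta(\tau)$.

We compose these maps with local sections of $g\mapsto gz_*$. By compactness, we get a finite open cover $(\mathcal O_i)$ of $\mathcal M$ and bounded continuous maps $\zeta_i$ such that $\Pi(\zeta_i(z))z_*=z$ on $\mathcal O_i$. The same word serves for all $i$, if we concatenate the words and set the unused parameters to zero. The operators $\Pi(\zeta)$ belong to $SU(\mathcal H_J)$, so their norms on $\mathcal G_r$ are bounded by a constant $C_J$.

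Let $\mathcal B$ be a closed ball of $\mathcal M$ centered at $z_*$, for the $L^2$ distance. We take it so small that

- every closed ball of $\mathcal M$ with the same radius lies in some $\mathcal O_i$,
- $\|z-z_*\|_r\leqslant\eta_0/2$ for $z\in\mathcal B$.

By Brouwer's theorem, applied in a chart, there exists $\eta_2>0$ such that every continuous map $\Theta:\mathcal B\to\mathcal M$ with $\sup_{\mathcal B}\|\Theta(z)-z\|\leqslant\eta_2$ takes the value $z_*$.

*Second step: We approach $z_*$.* Let $\eta>0$. Let $P_n$ be the orthogonal projection on $\mathcal H_n$ and let $G_n$ be the Gram matrix of $P_nf$. For large $n$, the family $(P_nf)G_n^{-1/2}$ is orthonormal, so some $R_n\in SU(\mathcal H_n)$ sends it to $z_*$. Then

$$
R_nf=z_*G_n^{1/2}+(f-P_nf)\longrightarrow z_*\quad\text{in }\mathcal G_r^N .
$$

Fix $n$ such that $\|R_nf-z_*\|_r\leqslant\eta$. We apply Proposition 4 to a word representing $R_n$, followed by the word of the first step. We only display the parameters $\zeta$ of the latter. We obtain $\varepsilon$ such that the controls (18) are smaller than $\epsilon$ and

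$$
\|U_\varepsilon(\zeta_i(z))f-z\|_r\leqslant(1+C_J)\eta,\qquad\forall i,\ \forall z\in\mathcal O_i .
$$

*Third step: We reach $z_*$.* Let $L$ be the length of the whole word and let $T\geqslant L/\varepsilon+1$. Since $e^{iTA}$ is an isometry of $\mathcal M$, the ball $e^{iTA}\mathcal B$ lies in some $\mathcal O_i$. For $z\in\mathcal B$, set

$$
f_z:=e^{-iTA}\,U_\varepsilon\big(\zeta_i(e^{iTA}z)\big)f .
$$

The control (18), extended by zero, steers $f$ to $e^{iA}f_z$ at time $T-1$. Moreover,

$$
\|Qf_z\|_r\leqslant\|f_z-z\|_r\leqslant(1+C_J)\eta .
$$

For small $\eta$, Proposition 3 gives a control on $(T-1,T)$, of size at most $C\eta$, that leads to $\Theta(z):=\Gamma(f_z)$ at time $T$. By unitarity, $\Theta(z)\in\mathcal M$. The map $\Theta$ is continuous and $\|\Theta(z)-z\|\leqslant C\eta$, where $C$ does not depend on $\eta$, $n$, $\varepsilon$ or $T$. We choose $\eta$ such that $C\eta<\min(\eta_2,\epsilon)$. Then $\Theta(z)=z_*$ for some $z\in\mathcal B$. $\Box$

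**Proof of Theorem 1:** By Theorem 2 and Proposition 6 (in Appendix A), there exists $a\in(0,\epsilon/2)$ such that $A_a$ satisfies (H1) and (H2).

On $[0,1]$, we use the control $u(t):=a\int_0^t\chi$. Since $\psi_0\in\mathcal G_1^N$, Proposition 1 gives $[\psi]_{1/2}(1)<\infty$. As $u=a$ near $t=1$, this means that $\psi(1)$ belongs to the space $\mathcal G_{1/2}^N$ associated with $A_a$. Then we apply Proposition 5 to the potential $V-ax$, with $\epsilon/2$.

Thus, for every large $T_1$, there is a smooth control $u_1$ that steers $\psi_0$ to the real family $z_*$ of $A_a$ in time $T_1$. It satisfies $\|u_1\|_{L^\infty}<\epsilon$, vanishes near $0$, and equals $a$ near $T_1$. In the same way, we get a control $u_2$ that steers $\overline{\psi_f}$ to $z_*$ in some time $T_2$.

If $\psi$ solves (1) with the control $u_2$, then $\overline{\psi(T_2-t)}$ solves (1) with the control $u_2(T_2-t)$. The latter therefore steers $z_*$ to $\psi_f$. Its concatenation with $u_1$ has all the required properties. $\Box$

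## 3 The dipolar coefficients

In this section, $j\leqslant k$, the index $k$ is large, and we write

$$
\mu:=\lambda_j,\qquad E:=\lambda_k,\qquad\omega:=E-\mu,\qquad X:=E^{1/(2m)},\qquad h:=X^{-m-1}=E^{-\rho}.
$$

By (4), $1/h$ is comparable to $k$. The index $j$ is fixed, except in Subsection 3.4.

### 3.1 Two elementary tools

**Lemma 2.** *For all $j,k$ and $l\geqslant1$, the moments $M_l:=\int x^l\varphi_j\varphi_k\,dx$ satisfy*

$$
\omega^2M_l=\int\Big[2l(l-1)(2V-\mu-E)x^{l-2}+2lV'x^{l-1}\Big]\varphi_j\varphi_k\,dx-l(l-1)(l-2)(l-3)M_{l-4},\tag{19}
$$

*where terms with a zero coefficient are omitted.*

**Proof of Lemma 2:** Let $w:=\varphi_j\varphi_k$, $B:=2V-\mu-E$ and $W:=\varphi_j\varphi_k'-\varphi_j'\varphi_k$. Then

$$
w''=Bw+2\varphi_j'\varphi_k',\qquad(2\varphi_j'\varphi_k')'=Bw'+\omega W,\qquad W'=-\omega w .
$$

Hence $w''''=(Bw)''+(Bw')'-\omega^2w$. We multiply by $x^l$ and integrate by parts. $\Box$

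For a function $y$, we put $n_y(x):=|y(x)|+E^{-1/2}|y'(x)|$.

**Lemma 3.** *For every $R>0$, there exists $C>0$ such that*

$$
n_{\varphi_j}(x)\geqslant e^{-C/h},\qquad n_{\varphi_k}(x)\geqslant e^{-C/h},\qquad x\in[-RX,RX].\tag{20}
$$

**Proof of Lemma 3:** Let $y$ be $\varphi_j$ or $\varphi_k$. We have $\int x^{2m}y^2\leqslant CE$. After increasing $R$, half of the mass of $y$ lies in $[-RX,RX]$, so $n_y\geqslant cX^{-1/2}$ at some point of this interval. On the same interval, the equation gives $|n_y'|\leqslant C\sqrt E\,n_y$. Since $X\sqrt E=1/h$, Gronwall's lemma concludes. $\Box$

### 3.2 Proof of Theorem 2 for quartic potentials

*First step: We treat even potentials.* Let $V=x^4+c_2x^2+c_0$ and let $k-j$ be odd. Then (19) reads

$$
4l(l+1)M_{l+2}=(\omega^2-4c_2l^2)M_l+2l(l-1)(\mu+E-2c_0)M_{l-2}+l(l-1)(l-2)(l-3)M_{l-4}.
$$

Thus $M_1=b_{jk}$ determines all the odd moments. By induction,

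$$
|M_l|\leqslant(CE)^l\,|b_{jk}|\quad\text{for odd }l\leqslant E .
$$

On $[2X,\infty)$, we have $V>E$. With a suitable choice of signs, $\varphi_j$ and $\varphi_k$ are positive, decreasing and convex there. Such a function satisfies $y(x)\geqslant y(x+1)+|y'(x+1)|$. By (20), we get $\varphi_j\varphi_k\geqslant e^{-C/h}$ on $[4X,4X+1]$. For odd $l$, the function $x^l\varphi_j\varphi_k$ is even, so

$$
M_l\geqslant2(4X)^le^{-C/h}-(2X)^l .
$$

The right hand side exceeds $1$ for some odd $l\leqslant C'/h$, and $C'/h\leqslant E$ for large $k$. Therefore $|b_{jk}|\geqslant e^{-Ck\log k}$.

*Second step: We propagate the bound with respect to $a$.* For any quartic $V$, there exists $a_1$ such that $V-a_1x$ is even after a translation. Translations do not change $b_{jk}$ for $j\neq k$. So the first step applies to $b_{jk}(a_1)$.

Let $a_0\in\mathbb R$. From $x^4\leqslant C(A_{a_0}+C)$ and the operator monotonicity of the square root, we get $\|xf\|\leqslant C\|(A_{a_0}+C)^{1/4}f\|$. By (4), the gaps next to $\lambda_k(a_0)$ are at least $2c(1+|\lambda_k(a_0)|)^{1/4}$. Hence $\|x(A_{a_0}-z)^{-1}\|$ is bounded, uniformly in $k$, on the circle

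$$
|z-\lambda_k(a_0)|=c(1+|\lambda_k(a_0)|)^{1/4}.
$$

By a Neumann series, the rank one spectral projections $\pi_k(a)$ are holomorphic and uniformly bounded in a disc centered at $a_0$ that does not depend on $k$. For fixed $j$, the same is true of

$$
F_k(a):=\operatorname{Tr}\big(x\pi_j(a)x\,\pi_k(a)\big),
$$

which equals $b_{jk}(a)^2$ for real $a$. Thus, if $I\ni a_1$ is a compact interval, the $F_k$ are holomorphic and uniformly bounded in a fixed complex neighborhood of $I$.

We now use Cartan's estimate [18, Lecture 11]. Let $F$ be holomorphic with $|F|\leqslant1$ on $|a-a_0|\leqslant2eR$, and let $\eta\in(0,1)$. Then

$$
\log|F(a)|\geqslant C\big(1+\log(1/\eta)\big)\log|F(a_0)|
$$

for $|a-a_0|\leqslant R$, outside discs whose radii have sum at most $\eta R$.

Starting from $a_1$, a bounded number of applications with $\eta=1/10$ covers $I$ with such discs of radius $R$, centered at real points where $\log|F_k|\geqslant-Ck\log k$. We apply the estimate once more in each of them, with $\eta=k^{-2}$. We find that $|F_k|\geqslant e^{-Ck(\log k)^2}$ on $I$, outside a set of measure $O(k^{-2})$. The Borel–Cantelli lemma gives (3) for almost every $a\in I$. $\Box$

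### 3.3 Proof of Theorem 2 for higher degrees

Let $m\geqslant3$. Since $V$ is arbitrary, we may take $a=0$. We show that $b_{jk}$ is dominated by two contributions, coming from $+\infty$ and $-\infty$, which have the same sign when $k-j$ is odd. The symbol $o(1)$ refers to $k\to\infty$, and $W(f,g):=fg'-f'g$.

*First step: Subdominant solutions.* We apply Sibuya's theorem [27, Theorem 6.1] in the variables $x$ and $e^{-i\pi/(m+1)}x$. For each real $\lambda$, it gives entire solutions $y_0(\cdot,\lambda)$ and $y_1(\cdot,\lambda)$ of $y''=(V-\lambda)y$ such that

$$
y_0\sim x^{-m/2-\nu}e^{-\Phi(x)},\qquad y_1\sim x^{-m/2+\nu}e^{\Phi(x)},\qquad y_0'\sim-x^my_0,\qquad y_1'\sim x^my_1\tag{21}
$$

as $x\to\infty$. Here $\Phi=x^{m+1}/(m+1)+\cdots$ is a real polynomial, $\nu$ is real, and neither depends on $\lambda$. The asymptotics of $y_n$ hold in closed subsectors of $|\arg x-n\pi/(m+1)|<3\pi/(2m+2)$. Since $m\geqslant3$, both hold for $0\leqslant\arg x\leqslant\pi/m$.

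The function $y_0$ is real on $\mathbb R$, and $W(y_0,y_1)=2$. Therefore, on $\mathbb R$ and for $\lambda=E$, there is a real constant $\kappa$ such that

$$
\Im y_1=\kappa\,y_0,\qquad\Im(\overline{y_1}\,y_1')=-2\kappa.\tag{22}
$$

Moreover, $\varphi_j=\beta_j\,y_0(\cdot,\mu)$ and $\varphi_k=\beta_k\,y_0(\cdot,E)$, with real nonzero $\beta_j,\beta_k$.

*Second step: Estimates on a ray.* Let $\vartheta<\pi/m$ be close to $\pi/m$. On the ray $x=te^{i\vartheta}$, the equation becomes $y_{tt}=q_\lambda y$, where

$$
q_\lambda(t):=e^{2i\vartheta}\big(V(te^{i\vartheta})-\lambda\big).
$$

The two leading terms of $q_E$ have arguments $(2m+2)\vartheta-2\pi$ and $2\vartheta-\pi$. These lie in $(-\pi,\pi)$ and differ by less than $\pi$. The other terms are $o(t^{2m}+E)$, uniformly in $t\geqslant0$. So $|q_E|\geqslant c(t^{2m}+E)$, and $q_E$ stays in a closed sector that avoids the negative axis. We use principal roots.

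The Liouville–Green theorem [26, Chapter 6, §11] gives a decaying solution

$$
q_E^{-1/4}\exp\Big(-\int_0^t\sqrt{q_E}\Big)\big(1+e(t)\big),\qquad|e|+\frac{|e'|}{|q_E|^{1/2}}\leqslant C\big(e^{\mathcal V(t)}-1\big),\tag{23}
$$

where

$$
\mathcal V(t):=\int_t^\infty\big|q_E^{-1/4}(q_E^{-1/4})''\big|\leqslant C(t+X)^{-m-1}\leqslant Ch .
$$

By (21), $y_1(\cdot,E)$ decays on the ray, so it is a multiple of (23). In particular,

$$
y_1'(0,E)=i\sqrt E\,\big(1+O(h)\big)\,y_1(0,E).\tag{24}
$$

By (22), it follows that $\kappa<0$.

The same theorem applies to $q_\mu$ for large $t$. By (21), the ratio $y_1(x,E)/y_1(x,\mu)$ tends to $1$ at infinity. Hence, for a fixed $\tau_0\in(0,1)$ and uniformly for $t\geqslant\tau_0X$,

$$
\frac{y_1(x,E)}{y_1(x,\mu)}=\frac{q_\mu^{1/4}}{q_E^{1/4}}\,e^{-H(t)}\big(1+o(1)\big),\qquad H(t):=\int_t^\infty\frac{e^{2i\vartheta}\omega}{\sqrt{q_\mu}+\sqrt{q_E}}.\tag{25}
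$$

By rescaling, $hH(\tau X)=H_\vartheta(\tau)+o(1)\tau^{1-m}$ uniformly for $\tau\geqslant\tau_0$. Here $H_\vartheta$ is the function $H$ that corresponds to $V=x^{2m}$, $\mu=0$, $E=1$. As $\vartheta\to\pi/m$,

$$
\tau^{m-1}H_\vartheta(\tau)\longrightarrow e^{i\pi/m}\,\tau^{m-1}\int_\tau^\infty\frac{d\sigma}{\sigma^m+\sqrt{\sigma^{2m}-1}}
$$

uniformly for $\tau\geqslant1$, and $H_\vartheta'$ stays bounded on $(0,1]$. The last integral is strictly larger than $\tau^{1-m}/(2m-2)$. Furthermore,

$$
\cos\frac\pi m\,\Big(\frac1{2m-2}+\frac1{m+1}\Big)\geqslant\frac1{m+1}.
$$

This is an equality for $m=3$, and it follows from $\frac32\cos\frac\pi4>1$ for $m\geqslant4$.

So we may fix $\tau_0$ close to $1$, and then $\vartheta$ close to $\pi/m$, such that

$$
\Re H_\vartheta(\tau)\geqslant c\,\tau^{1-m}\ \ (\tau\geqslant\tau_0),\qquad\ell:=\Re H_\vartheta(\tau_0)-\frac{\tau_0^{m+1}\cos((m+1)\vartheta)}{m+1}>\frac1{m+1}.\tag{26}
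$$

Let $z_+:=\tau_0e^{i\vartheta}$, $x_+:=Xz_+$, $x_-:=-\overline{x_+}$, and

$$
S(z):=\int_0^z\sqrt{1-w^{2m}}\,dw,\qquad|z|\leqslant1 .
$$

Since $S(\tau_0e^{i\pi/m})=e^{i\pi/m}S(\tau_0)$, we may also require that $|S(z_+)|<S(1)$ and $d:=\Im S(z_+)>0$.

By (21) and (25), $|y_1(x_+,E)|=e^{(-\ell+o(1))/h}$. On the other hand, $h\int_0^{\tau_0X}\sqrt{q_E}\to-iS(z_+)$. Thus (23) gives, for $y_1=y_1(\cdot,E)$,

$$
n_{y_1}(x_+)=|y_1(0)|\,e^{(-d+o(1))/h},\qquad|y_1(0)|=e^{(d-\ell+o(1))/h}.\tag{27}
$$

*Third step: The contribution of infinity.* Let

$$
\mathcal T:=\int_{x_+}^{\infty e^{i\vartheta}}x\,y_0(x,\mu)\,y_1(x,E)\,dx .
$$

By (21) and (25), the integrand equals $x^{1-m}q_\mu^{1/4}q_E^{-1/4}e^{-H}(1+o(1))$. We substitute $x=\omega^{1/(m-1)}w$. The lower limit tends to $0$. For fixed $w$, we have $q_\mu/q_E\to1$ and $H\to-w^{1-m}/(2m-2)$. By (26), the rescaled integrand is dominated by the integrable function $C|w|^{1-m}\exp(-c|w|^{1-m})$. Hence

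$$
\omega^{\frac{m-2}{m-1}}\,\mathcal T\longrightarrow\int_0^{\infty e^{i\vartheta}}w^{1-m}e^{\frac{w^{1-m}}{2m-2}}\,dw=-e^{\frac{i\pi}{m-1}}\int_0^\infty t^{1-m}e^{-\frac{t^{1-m}}{2m-2}}\,dt .
$$

We have rotated the ray to $\arg w=\pi/(m-1)$, through a sector where $\Re w^{1-m}<0$. As $m\geqslant3$, we conclude that

$$
\Im\mathcal T=-\big(\gamma+o(1)\big)\,\omega^{-\frac{m-2}{m-1}}\quad\text{with }\gamma>0.\tag{28}
$$

*Fourth step: Decomposition of $b_{jk}$.* Let $F_+:=(\beta_k/\kappa)\,y_1(\cdot,E)$. We mark with a tilde the objects associated with the potential $V(-x)$ and the eigenfunctions $\varphi_j(-x)$, $\varphi_k(-x)$. The numbers $\tau_0,\vartheta,\ell,d,\gamma$ are unchanged. We set

$$
F_-(x):=-\overline{\widetilde F_+(-\overline x)} .
$$

Both $F_\pm$ are entire solutions of $y''=(V-E)y$, and $\Im F_\pm=\varphi_k$ on $\mathbb R$.

By (21), $x\varphi_jF_+=O(|x|^{1-m})$ in the sector $0\leqslant\arg x\leqslant\vartheta$. So the path in $\int_0^\infty x\varphi_jF_+$ may be moved to the ray. We do the same on the left, and we obtain

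$$
b_{jk}=\frac{\beta_j\beta_k}{\kappa}\,\Im\mathcal T-\frac{\widetilde\beta_j\widetilde\beta_k}{\widetilde\kappa}\,\Im\widetilde{\mathcal T}+\Im\mathcal R,
$$

$$
\mathcal R:=\int_{x_-}^{x_+}x\varphi_jF_+\,dx+\int_{x_-}^0x\varphi_j\,(F_--F_+)\,dx .
$$

Since $\varphi_n$ has exactly $n$ real zeros, all simple, $\beta_n\widetilde\beta_n$ has the sign $(-1)^n$. Also $\kappa,\widetilde\kappa<0$. When $k-j$ is odd, (28) shows that the first two terms of $b_{jk}$ have the same sign.

Let $n_0:=n_{\varphi_k}(0)$. By (24), $|F_\pm(0)|$ is comparable to $n_0$. By (27), $|\beta_k/\kappa|=n_0e^{(\ell-d+o(1))/h}$. Therefore

$$
|b_{jk}|\geqslant n_0\,e^{(\ell-d+o(1))/h}-|\mathcal R|,\qquad n_{F_\pm}(x_\pm)\leqslant n_0\,e^{(-d+o(1))/h}.\tag{29}
$$

*Fifth step: The remainder is negligible.* We have $S(z)=z-\sum_{n\geqslant1}s_nz^{2mn+1}$ with $s_n>0$, so $|S(z)|\geqslant S(|z|)$. By Rouché's theorem, $S$ has a holomorphic inverse on the disc of radius $S(1)$, with values in the open unit disc. Consider the two segments that join $-\overline{S(z_+)}$ to $S(z_+)$ and to $0$. Let $\mathcal C_1$ and $\mathcal C_2$ be their images by $XS^{-1}$. These paths lie in $|x|<X$, and they join $x_-$ to $x_+$ and to $0$.

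If $y''=(V-E)y$, the vector $U(z):=(y,E^{-1/2}y')(Xz)$ satisfies

$$
h\,\frac{dU}{dz}=\left[\begin{pmatrix}0&1\\z^{2m}-1&0\end{pmatrix}+o(1)\right]U .
$$

The matrix is holomorphically diagonalizable in the unit disc, with eigenvalues $\pm iS'(z)$. By Gronwall's lemma, along a fixed path of this disc, $n_y$ changes at most by the factor $\exp\big((\int|d\,\Im S|+o(1))/h\big)$. This factor is $e^{o(1)/h}$ on $\mathcal C_1$, and $e^{(d+o(1))/h}$ on $\mathcal C_2$.

By (29), we get $n_{F_+}\leqslant n_0e^{(-d+o(1))/h}$ on $\mathcal C_1$. Let $D:=F_--F_+$. Computing the Wronskian at $x_-$, we find

$$
|W(F_+,D)|=|W(F_+,F_-)|\leqslant n_0^2\,e^{(-2d+o(1))/h}.
$$

Now $D$ is real on $\mathbb R$. Computing the same Wronskian at $0$ with (24), we find $|W(F_+,D)|\geqslant c\,n_0\,n_D(0)$. Hence $n_D(0)\leqslant n_0e^{(-2d+o(1))/h}$, and so $n_D\leqslant n_0e^{(-d+o(1))/h}$ on $\mathcal C_2$.

Finally, Gronwall's lemma along rays, applied to $|\varphi_j|+(|x|+C)^{-m}|\varphi_j'|$, gives $|\varphi_j(x)|\leqslant\exp\big(\frac{1+o(1)}{(m+1)h}\big)$ for complex $|x|\leqslant X$. Thus

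$$
|\mathcal R|\leqslant n_0\exp\Big(\frac1h\Big(\frac1{m+1}-d+o(1)\Big)\Big).
$$

Since $\ell>1/(m+1)$, the first term in the lower bound (29) dominates. With (20), we obtain $|b_{jk}|\geqslant e^{-C/h}\geqslant e^{-C'k}$. $\Box$

### 3.4 Proof of Theorem 3

**Lemma 4.** *There exist $c_0,C>0$ such that $|b_{jk}|\leqslant C(1+\min(j,k))\,e^{-c_0|k-j|}$ for all $j,k$.*

**Proof of Lemma 4:** The case $j=k$ follows from $\int x^{2m}\varphi_k^2\leqslant C(1+|E|)$. So we may assume that $j<k$ and that $k$ is large. Let $Y:=RX$, with $R$ a large constant, and let $1\leqslant l\leqslant1/h$. From $(\varphi_k^2)''\geqslant2(V-E)\varphi_k^2$, we get

$$
\int\big[(V-E)x^{2l}-2l^2x^{2l-2}\big]\varphi_k^2\leqslant0 .
$$

The bracket is at least $Ex^{2l}$ for $|x|\geqslant Y$, and at least $-3EY^{2l}$ for $|x|\leqslant Y$. Hence $\int x^{2l}\varphi_k^2\leqslant4Y^{2l}$. Thus $m_l:=\max_{i\leqslant l}|M_i|Y^{-i}$ is at most $2$.

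By (4), $\omega\geqslant c(k-j)Y^{m-1}$. Since $M_0=0$, (19) gives

$$
m_l\leqslant C\Big(\frac l{k-j}\Big)^2m_{l+2m-2}\leqslant\frac12\,m_{l+2m-2}\qquad\text{for }1\leqslant l\leqslant c_1(k-j).
$$

Here $c_1$ is small, and in particular $c_1k+2m\leqslant1/h$. By iteration, $|b_{jk}|\leqslant CYe^{-c(k-j)}$. We conclude with $Y\leqslant C(1+j)(1+k-j)$. $\Box$

**Proof of Theorem 3:** First, let $u$ be smooth. For $n\geqslant1$, set

$$
n_k:=\min(1+k,n),\qquad g_k(t):=e^{\sigma(t)n_k}|\langle\psi(t),\varphi_k\rangle|,
$$

where $0<\sigma(t)\leqslant c_0/2$. Since $(b_{jk})$ is real and symmetric,

$$
\frac d{dt}\sum_kg_k^2\leqslant2\sigma'\sum_kn_kg_k^2+2|u|\sum_{j,k}|b_{jk}|\sinh\big(\sigma|n_k-n_j|\big)\,g_jg_k .
$$

If $n_j\neq n_k$, then $1+\min(j,k)\leqslant\sqrt{n_jn_k}$. By Lemma 4 and Young's inequality, the last term is at most $2C_0\sigma|u|\sum_kn_kg_k^2$, with $C_0$ independent of $n$. We take $\sigma(t):=\sigma(0)\exp(-C_0\int_0^t|u|)$ and let $n\to\infty$. We obtain

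$$
\sum_ke^{2\sigma(t)(1+k)}|\langle\psi(t),\varphi_k\rangle|^2\leqslant\sum_ke^{2\sigma(0)(1+k)}|\langle\psi(0),\varphi_k\rangle|^2,
$$

and the right hand side is finite for small $\sigma(0)$.

This estimate depends on $u$ only through $\|u\|_{L^1}$, and it bounds $\|x\psi(t)\|$. By (9), the solutions converge in $C^0([0,T],L^2)$ when smooth controls converge in $L^1$. The limit defines the solution for $u\in L^1$, and the estimate persists by Fatou's lemma. $\Box$

## 4 Conclusion, open problems, perspectives

Among confining polynomial traps on the line, the harmonic one is the only trap for which a uniform field fails to give exact controllability in $\mathcal E_\alpha$, $\alpha>1$. The exponent $\alpha=1$ is the threshold.

Several questions remain open. We do not know which elements of $\mathcal E_1$ are reachable from the ground state. Our control time comes from averaging, and we do not know whether large controls can make it arbitrarily small. Finally, Theorem 2 uses the polynomial form of $V$. Its extension to other superquadratic potentials is the main missing step for a more general version of Theorem 1.

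## A Genericity of the non-resonance assumption

**Proposition 6.** *The operator $A_a$ satisfies (H2) for every $a\in\mathbb R$ outside a countable set.*

**Proof:** By (5) and the simplicity of the spectrum, $\lambda_k(a)$ and $b_{k,k+1}(a)^2$ are real analytic on $\mathbb R$. It suffices to show that none of the countably many relations excluded by (H2) holds identically. We let $a\to+\infty$.

Let $x_a$ be the large solution of $V'(x_a)=a$. Put $\kappa:=\sqrt{V''(x_a)/2}$ and $g:=\kappa^{-1/2}x_a^{-1}$, so that $g\to0$. In the variable $y=\kappa^{1/2}(x-x_a)$, we have $A_a=V(x_a)-ax_a+\kappa B_a$, where

$$
B_a=-\frac{d^2}{dy^2}+y^2+\sum_{n=3}^{2m}\gamma_n(a)\,g^{n-2}y^n,\qquad\gamma_n(a)\to\gamma_n:=\binom{2m}n\Big/\binom{2m}2 .
$$

The polynomial $z^{-2}\big((1+z)^{2m}-1-2mz\big)$ has a positive minimum on $\mathbb R$. So the potential of $B_a$ is at least $cy^2$, uniformly for large $a$.

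We use the classical harmonic approximation (see [28]). By the min-max principle and compactness, the $k$-th eigenvalue of $B_a$ tends to $2k+1$. The eigenfunction tends in $L^2$, up to sign, to the $k$-th Hermite function, and its product with $y$ stays bounded in $L^2$. Hence $b_{k,k+1}(a)\neq0$ for large $a$.

The second order Rayleigh–Schrödinger quasimodes are polynomials times a Gaussian, and their error is $O(g^3)$. So the $k$-th eigenvalue of $B_a$ is

$$
2k+1+g^2\Big(\frac34\gamma_4(2k^2+2k+1)-\frac1{16}\gamma_3^2(30k^2+30k+11)\Big)+o(g^2).
$$

We have $\frac32\gamma_4-\frac{15}8\gamma_3^2=-\frac1{12}(m-1)(4m-1)$. Therefore

$$
\frac{\lambda_{k+1}(a)-\lambda_k(a)}\kappa=2-\frac{(m-1)(4m-1)}6(k+1)\,g^2+o(g^2).
$$

Assume that $\lambda_l-\lambda_j\equiv\lambda_{k+1}-\lambda_k$. The leading order gives $l=j+1$, and the next order gives $j=k$. $\Box$

## B Moment problems

We build biorthogonal functions from a canonical product and a multiplier, as in [15] by Fattorini and Russell. The notations are those of Section 2.

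**Proposition 7.** *Let $\Omega\subset\mathbb R$ be uniformly separated, with at most $CR^\rho$ points in any interval of length $R\geqslant1$. Let $t_0\in\mathbb R$ and $\delta\in(0,1]$. There are smooth functions $(\chi_\omega)_{\omega\in\Omega}$, supported in a common compact subset of $(t_0,t_0+\delta)$, such that $\widehat{\chi_\omega}(\omega)=1$, $\widehat{\chi_\omega}=0$ on $\Omega\setminus\{\omega\}$, and*

$$
\sup_t\,[\chi_\omega]_r\leqslant K(\delta)\,\Lambda(r|\omega|),\qquad r\in(0,1].
$$

**Proof:** Let

$$
G_\omega(\xi):=\prod_{\omega'\in\Omega\setminus\{\omega\}}\Big(1-\frac\xi{\omega'-\omega}\Big)=\sum_{n\geqslant0}p_n\xi^n .
$$

The number $n(R)$ of points $\omega'\in\Omega$ with $0<|\omega'-\omega|\leqslant R$ is at most $CR^\rho$ for every $R>0$, uniformly in $\omega$. Hence

$$
\sum_n|p_n||\xi|^n\leqslant\prod_{\omega'\neq\omega}\Big(1+\frac{|\xi|}{|\omega'-\omega|}\Big)=\exp\int_0^\infty\frac{|\xi|\,n(R)}{R(R+|\xi|)}\,dR\leqslant e^{C|\xi|^\rho}.
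$$

Define $g_\omega$ by $\widehat{g_\omega}(\xi):=G_\omega(\xi)\,e^{it_0\xi}\,\widehat\chi(\delta\xi)$. By the previous bound, $g_\omega$ is the uniformly convergent sum

$$
\sum_np_n(i\partial_t)^n\Big[\delta^{-1}\chi\Big(\frac{t-t_0}\delta\Big)\Big].
$$

So it is supported in $t_0+\delta\operatorname{Supp}\chi$. By (6) and the inequalities $\rho<1/s<\theta_1$,

$$
[g_\omega]_1\leqslant C\int_{\mathbb R}\exp\big(s|\xi|^{1/s}+C|\xi|^\rho-|\delta\xi|^{\theta_1}\big)\,d\xi\leqslant K(\delta).
$$

The function $\chi_\omega:=e^{-i\omega t}g_\omega$ has the required moments. The estimate follows from $[e^{-i\omega t}]_r=\Lambda(r|\omega|)$. $\Box$
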